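\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title{A power saving for the clique number of Paley graphs in every odd degree greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q=p^{2s+1}$, where $p\equiv 1 \pmod 4$ is prime and $s\geq 1$. Hanson and Petridis for prime fields, and Yip for $\F_q$, improved the square root bound for the clique number of the Paley graph by a constant factor. We show that the clique number of the Paley graph over $\F_q$ is $O\big(p^s(\log p)^{10}\big)$, with an absolute implied constant. This is a power saving in every fixed odd degree greater than one, and it gives $q^{1/3+o(1)}$ when $q=p^3$. The same bound holds for all generalized Paley graphs over $\F_q$. For cubic Paley graphs of order $p^3$ it is sharp up to the logarithmic factor.
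\end{abstract}

\section{Introduction}

In this paper $p$ is a prime, $q$ is a power of $p$, and logarithms are natural. We write $\omega(G)$ for the clique number of a graph $G$.

Suppose that $d\geq 2$ divides $q-1$ and that $-1$ is a $d$-th power in $\F_q$. The {\em generalized Paley graph} $GP(q,d)$ has vertex set $\F_q$, with $x$ joined to $y$ when $x-y$ is a nonzero $d$-th power. For $q\equiv 1\pmod 4$, the graph $P_q=GP(q,2)$ is the {\em Paley graph}. All these graphs have clique number at most $\sqrt q$. We will use this classical bound in its bipartite form.

\begin{lem}\label{trivial}
If $H$ is a proper subgroup of $\F_q^*$ and $A,B\subset\F_q$ satisfy $A-B\subset H$, then $|A||B|\leq q$.
\end{lem}

\begin{proof}
Take a nontrivial multiplicative character $\chi$ that is trivial on $H$. Then
$$
|A||B|^2\leq\sum_{x\in\F_q}\Big|\sum_{b\in B}\chi(x-b)\Big|^2=|B|(q-|B|).\qedhere
$$
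\end{proof}

If $q$ is a square, then a subfield gives $\omega(P_q)=\sqrt q$ \cite{BDR}. Otherwise $\omega(P_q)$ is expected to be polylogarithmic in $q$, and Cohen \cite{Co} proved that $\omega(P_q)\gg\log q$. The central problem is therefore to lower the exponent $1/2$ when $q$ is an odd power of $p$.

Bachoc, Matolcsi and Ruzsa \cite{BMR} subtracted $1$ from the square root bound for many such $q$. The first gain by a constant factor came from Stepanov's method.

\begin{thm}[Hanson and Petridis \cite{HP}]\label{HP}
For primes $p\equiv 1\pmod 4$ we have $\omega(P_p)\leq(\sqrt{2p-1}+1)/2$.
\end{thm}

Di Benedetto, Solymosi and White \cite{DSW} found another proof, and Cochrane, Yip and Yoo \cite{CYY} recently replaced $2p-1$ by $2p-17$ for $p>41$. Yip carried the method over to extension fields.

\begin{thm}[Yip \cite{Yip}]\label{Yip}
For $q=p^{2s+1}$ with $p\equiv 1\pmod 4$ we have
$$
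\omega(P_q)\leq\min\bigg(p^s\bigg\lceil\sqrt{\frac p2}\bigg\rceil,\ \sqrt{\frac q2}+\frac{p^s+1}{4}+\frac{\sqrt{2p}}{32}p^{s-1}\bigg).
$$
\end{thm}

He later proved that $\omega(GP(q,d))\leq\sqrt{q/d}+\sqrt{q/p}$ for non-square $q$ \cite{Yip3}. Boutros, Cascudo, Cramer, van Gent and Xing \cite{BCCGX} have obtained stronger bounds for certain sparse graphs, such as the case $d=(p-1)/2$. For fixed $d$ and $s$, however, all the upper bounds we have found in the literature are of order $\sqrt q$.

We lower the exponent for every $s\geq1$. The heart of the paper is the following statement, which has two free parameters.

\begin{thm}\label{key}
Let $q=p^{2s+1}$ with $s\geq 1$, let $H$ be a proper subgroup of $\F_q^*$, and let $A,B\subset\F_q$ satisfy $A-B\subset H$. Let $v\geq 2$ and $z$ be integers with
$$
8v\leq z\leq p/40\qquad\text{and}\qquad v\,(2^{10}v^8z)^v<p^{v-1}.
$$
If $|B|\geq v^2p^s$, then $|A|z\leq 17v^2p^{s+1}$.
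\end{thm}

Taking $v$ close to $\log p$ gives our main result.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $q=p^{2s+1}$ with $s\geq 1$, and let $H$ be a proper subgroup of $\F_q^*$. If $A,B\subset\F_q$ satisfy $A-B\subset H\cup\{0\}$, then
$$
\min(|A|,|B|)\leq Cp^s(\log p)^{10}.
$$
In particular, if $p\equiv 1\pmod 4$, then
$$
\omega(P_q)\leq C\sqrt{q/p}\,(\log p)^{10}.
$$
\end{thm}

Thus $\omega(P_{p^n})\leq (p^n)^{\frac12-\frac1{2n}+o(1)}$ as $p\to\infty$, for each odd $n\geq 3$. The exponents for $n=3,5,7$ are $1/3$, $2/5$ and $3/7$. For $n=3$ the exponent cannot be improved in this generality.

\begin{cor}\label{cubic}
If $d\geq 2$ divides $p^2+p+1$, then
$$
p\leq\omega(GP(p^3,d))\leq Cp(\log p)^{10}.
$$
This includes the cubic Paley graph $GP(p^3,3)$ for every prime $p\equiv 1\pmod 3$.
\end{cor}

Yip \cite{Yip2} showed that $\F_p$ is a maximal clique of this cubic Paley graph. Corollary \ref{cubic} shows that it is also of maximum size, up to a power of $\log p$. We also confirm \cite[Conjecture 1.8]{Yip}.

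\begin{cor}\label{conj}
There is an absolute constant $c$ such that $\omega(P_q)\leq\sqrt{q/2}+cp^{s-1}$ whenever $q=p^{2s+1}$, $p\equiv1\pmod 4$ and $s\geq1$.
\end{cor}

Our results do not cover prime fields, and they give no power saving when $p$ is fixed and $s$ grows. The conjectured polylogarithmic bound also remains open.

We start from the auxiliary polynomials of \cite{HP} and \cite{Yip}, which are linear combinations of high powers of $X-b$ with $b\in B$. We replace $X-b$ by a product of $v$ such factors. The usual difficulty is to prove that an auxiliary polynomial is nonzero, and we do not attempt this. Instead we prove that all our auxiliary polynomials vanish identically, and read this as an inclusion between two spaces of functions on $B^v$. (Identically vanishing specializations are also used, for sumsets of subgroups, by Cochrane, Cochrane and Spencer \cite{CCS}.)

The exponent $(q-1)/2$ has $2s+1$ digits in base $p$. We divide them into a single digit and two blocks of length $s$. One inclusion trades the first block for the second, and another trades it back. Together they show that a certain space grows very little when it is multiplied by all polynomials of degree less than $p$ in each of the $v$ variables. A dimension count then gives a contradiction.

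Section \ref{sec2} contains the zero estimate behind the two inclusions. The results above are proved in Section \ref{sec3}. In Section \ref{sec4} we treat sets $A$ and $B$ of different sizes.

\section{Hyper-derivatives and a zero estimate}\label{sec2}

In this section we work over the algebraic closure $\overline{\F}_p$. As in \cite{Yip}, we use hyper-derivatives, also called Hasse derivatives; see \cite[Chapter 6]{LN}.

\begin{defn}
The hyper-derivatives $E^{(\alpha,\beta)}g$ of $g\in\overline{\F}_p[X,Y]$ are defined by
$$
g(x+X,y+Y)=\sum_{\alpha,\beta\geq0}E^{(\alpha,\beta)}g(x,y)\,X^\alpha Y^\beta .
$$
In one variable we write $E^{(\alpha)}$.
\end{defn}

The {\em bidegree} of a polynomial is the pair formed by its degrees in $X$ and in $Y$. B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$ (see \cite[Chapter IV]{Sh}) implies that, for coprime polynomials of bidegrees $(d,e)$ and $(d',e')$, the sum of the local intersection numbers in the affine plane is at most $de'+d'e$.

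\begin{lem}\label{ram}
Let $\Phi\in\overline{\F}_p[X,Y]$ be irreducible of bidegree $(d,e)$, with $\partial_X\Phi\neq0$. For a point $P=(x,y)$, let $k_P$ be the order of vanishing of $\Phi(X,y)$ at $X=x$. Then every $k_P$ is finite, and
$$
\sum_P\max(k_P-1,0)\leq 2de.
$$
\end{lem}

\begin{proof}
If $\Phi(X,y)$ were zero, then $\Phi$ would be a scalar multiple of $Y-y$, contrary to $\partial_X\Phi\ne0$. The polynomials $\Phi$ and $\partial_X\Phi$ are coprime. If $k_P\geq2$, then both lie in the ideal $\big(Y-y,(X-x)^{k_P-1}\big)$, so their intersection number at $P$ is at least $k_P-1$. Now apply B\'ezout's theorem.
\end{proof}

The next lemma measures vanishing by the index of a polynomial, in the sense of Roth \cite{Ro}.

\begin{lem}\label{zero}
Let $Q=p^s$ with $s\geq1$, and let $v,z$ be positive integers with $8v\leq z\leq p$. Let $S$ be a finite subset of the curve $Y=X^p$, or of the curve $X=Y^Q$. Suppose that $g\in\overline{\F}_p[X,Y]$ is nonzero, that
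$$
\deg_Xg\leq vp,\qquad \deg_Yg\leq 2vQ,
$$
and that $E^{(\alpha,\beta)}g$ vanishes on $S$ for all $\alpha<z$ and $\beta<4v$. Then $|S|z\leq 17v^2pQ$.
\end{lem}

\begin{proof}
Distinct points of $S$ differ in both coordinates. For $\Phi\neq0$ and $P\in S$, put
$$
\iota_P(\Phi)=\min\Big\{\frac{\alpha}{z}+\frac{\beta}{4v}: E^{(\alpha,\beta)}\Phi(P)\neq0\Big\}.
$$
This is a weighted order of vanishing, so $\iota_P(\Phi\Psi)=\iota_P(\Phi)+\iota_P(\Psi)$. The hypothesis gives $\iota_P(g)\geq1$. Hence
\begin{equation}\label{index}
|S|\leq\sum_\Phi\sum_{P\in S}\iota_P(\Phi),
\end{equation}
where $\Phi$ runs over the irreducible factors of $g$, repeated according to multiplicity. Denote the bidegree of $\Phi$ by $(d,e)$. Then $\sum_\Phi d\leq vp$ and $\sum_\Phi e\leq2vQ$, so $\sum_\Phi de\leq 2v^2pQ$.

First consider the factors with $\partial_X\Phi\neq0$. In the notation of Lemma \ref{ram} we have $\iota_P(\Phi)\leq k_P/z$. Therefore
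$$
\sum_{P\in S}\iota_P(\Phi)\leq\frac{\#\{P\in S:\Phi(P)=0\}+2de}{z}.
$$
The factor $X-Y^Q$ occurs at most $2v$ times, and it has at most $|S|$ zeros in $S$. Any other factor of this kind is coprime to both $Y-X^p$ and $X-Y^Q$. Then $\Phi(X,X^p)$ and $\Phi(Y^Q,Y)$ are nonzero and have degree at most $Qd+pe$, so $\Phi$ has at most $Qd+pe$ zeros in $S$. Altogether these factors contribute at most
$$
\frac{2v|S|+3vpQ+4v^2pQ}{z}\leq\frac{|S|}{4}+\frac{7v^2pQ}{z}
$$
to the right side of \eqref{index}.

Next consider the factors with $\partial_X\Phi=0$. Then $\Phi=\Psi(X^p,Y)$, where $\Psi$ is irreducible of bidegree $(d/p,e)$. Moreover $\partial_Y\Psi\neq0$, since otherwise $\Phi$ would be a $p$-th power. For $P=(x,y)$, let $k'_P$ be the order of vanishing of $\Psi(x^p,Y)$ at $Y=y$, so that $\iota_P(\Phi)\leq k'_P/(4v)$. Apply Lemma \ref{ram} to $\Psi$, with the variables exchanged, at the distinct points $(x^p,y)$. This gives
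$$
\sum_{P\in S}\iota_P(\Phi)\leq\frac{\#\{P\in S:\Phi(P)=0\}+2de/p}{4v}.
$$
At most $v$ of these factors have $d\geq p$. The others have $d=0$ and $e=1$. There are at most $2vQ$ of them, and each has at most one zero in $S$. So the factors of the second kind contribute at most
$$
\frac{v|S|+2vQ+4v^2Q}{4v}\leq\frac{|S|}4+\frac32vQ.
$$
Now \eqref{index} gives $|S|\leq14v^2pQ/z+3vQ$. Since $z\leq p$, the lemma follows.
\end{proof}

\section{Proof of the Main Result}\label{sec3}

We first prove Theorem \ref{key}, and then deduce Theorem \ref{main} and its corollaries. Fix $q=p^{2s+1}$ with $s\geq1$, and a proper subgroup $H$ of $\F_q^*$. Put
$$
Q=p^s,\qquad r_0=1,\qquad r_1=p,\qquad r_2=pQ.
$$
Since $pQ^2=q$, we have $(x^{r_2})^Q=x$ for every $x\in\F_q$.

\begin{lem}\label{digits}
Suppose that $p>40$. There are integers $\mu,\rho,\tau$, with $0<\mu<p$ and $0<\rho,\tau<Q$, whose least residues modulo $p$ lie in $[p/20,19p/20]$, such that every $u\in H$ satisfies
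\begin{align}
u^{\mu+1}(u^{r_1})^{\rho}&=(u^{r_2})^{\tau},\label{rel1}\\
u^{p-1-\mu}(u^{r_2})^{\tau}&=(u^{r_1})^{\rho+1}.\label{rel2}
\end{align}
\end{lem}

\begin{proof}
Let $d$ be the index of $H$. For $1\leq j\leq d-1$, write $m_j=j(q-1)/d$ in base $p$, with digits in positions $0,\dots,2s$. The digit in position $2s$ lies between $pj/d-2$ and $pj/d$. So it belongs to $[p/20,19p/20]$ whenever $d/10\leq j\leq 9d/10$, and this excludes at most $(d-1)/5$ values of $j$.

Multiplication by $p$ modulo $q-1$ permutes the numbers $m_j$ and rotates their digits. Hence the same count holds in every position. Since $3/5<1$, some $m=m_j$ has its digits in positions $0$, $1$ and $s+1$ all in $[p/20,19p/20]$. Write
$$
m=\mu+r_1\rho+r_2\nu,\qquad 0\leq\mu<p,\quad 0\leq\rho,\nu<Q,
$$
and put $\tau=Q-\nu$. Then $\mu,\rho,\tau$ have the stated sizes and residues.

For $u\in H$ we have $u^m=1$, that is, $u^\mu(u^{r_1})^\rho=(u^{r_2})^{-\nu}$. Multiplying by $u=(u^{r_2})^Q$ gives \eqref{rel1}. Multiplying \eqref{rel1} by $u^{p-1-\mu}$ gives \eqref{rel2}.
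\end{proof}

When $H$ is the group of squares, we simply have $\mu=(p-1)/2$, $\rho=(Q-1)/2$ and $\tau=(Q+1)/2$.

Let $v\geq 2$, let $B_1,\dots,B_v$ be pairwise disjoint nonempty subsets of $\F_q$, and put
$$
\Omega=B_1\times\dots\times B_v.
$$
We work in the algebra of functions from $\Omega$ to $\F_q$. For two subspaces $\mathcal X$ and $\mathcal Y$, let $\mathcal X\mathcal Y$ be the span of all products of an element of $\mathcal X$ with an element of $\mathcal Y$. This operation is commutative and associative, it preserves inclusions, and $\dim(\mathcal X\mathcal Y)\leq\dim\mathcal X\cdot\dim\mathcal Y$.

For $\bb=(b_1,\dots,b_v)\in\Omega$ and $i\in\{0,1,2\}$, put
$$
f_i(X)=\prod_{l=1}^v(X-b_l^{r_i}).
$$
Thus $f_i(a^{r_i})=f_0(a)^{r_i}$ for $a\in\F_q$. The coefficients of $f_i$ are functions of $\bb$, and we use them to define two families of subspaces.

\begin{defn}
Let $\cE_i(e)$ be the span of the coefficients of $f_i(X)^e$. Let $\cP_i(w)$ be the space of functions given by polynomials in $b_1^{r_i},\dots,b_v^{r_i}$ of degree at most $w$ in each of these $v$ arguments.
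\end{defn}

The space $\cE_i(e)$ contains the constants, and it contains $f_i(x)^e$ for every $x\in\F_q$. It is also immediate that
\begin{gather*}
\cE_i(e+e')\subset\cE_i(e)\cE_i(e'),\qquad \cE_i(1)\subset\cP_i(1),\qquad \cP_i(w)\cP_i(w')\subset\cP_i(w+w'),\\
\dim\cE_i(e)\leq ve+1,\qquad\dim\cP_i(w)\leq(w+1)^v.
\end{gather*}
The bound for $\dim\cE_i(e)$ is only linear in $v$. This is why a whole block of digits can be carried through the argument at little cost.

\begin{lem}\label{powers}
For $1\leq l\leq v$ and $0\leq k\leq p-1$, the function $b_l^k$ lies in $\cE_0(p-1)\cP_0(1)$.
\end{lem}

\begin{proof}
In characteristic $p$ we have
$$
f_0(X)^{p-1}\prod_{j\neq l}(X-b_j)=\bigg(\sum_{k=0}^{p-1}b_l^kX^{p-1-k}\bigg)\prod_{j\neq l}(X^p-b_j^p).
$$
Compare the coefficients of $X^{vp-1-k}$.
\end{proof}

Let $\Delta_i=\prod_l f_i'(b_l^{r_i})$ be the resultant of $f_i$ and $f_i'$. The sets $B_l$ are disjoint, so $\Delta_i$ vanishes nowhere on $\Omega$. The next lemma lowers an exponent by the identity familiar from Hermite reduction.

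\begin{lem}\label{lower}
Let $e\geq0$. If none of $e+1,\dots,e+k$ is divisible by $p$, then
$$
\Delta_i^k\,\cE_i(e)\subset\cE_i(e+k)\,\cP_i(2vk).
$$
\end{lem}

\begin{proof}
By induction it suffices to take $k=1$. The Sylvester matrix of $f_i$ and $f_i'$ has size $2v-1$ and entries in $\cP_i(1)$. Its cofactors give an identity $\Delta_i=Uf_i+Vf_i'$, where $U$ and $V$ are polynomials in $X$ with coefficients in $\cP_i(2v)$. Therefore
$$
\Delta_if_i^e=Uf_i^{e+1}+(e+1)^{-1}V\,(f_i^{e+1})'.
$$
Every coefficient on the right lies in $\cE_i(e+1)\cP_i(2v)$.
\end{proof}

For the next two propositions, let $A\subset\F_q$ and an integer $z$ satisfy
\begin{equation}\label{hyp}
A-B_l\subset H\quad(1\leq l\leq v),\qquad 8v\leq z\leq p/40,\qquad |A|z>17v^2pQ.
\end{equation}
In particular $p>40$. We fix $\mu,\rho,\tau$ as in Lemma \ref{digits} and put $K=4v$.

\begin{prop}\label{swap}
Under the assumptions \eqref{hyp}, we have
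\begin{align}
\cE_0(\mu+1+z)\,\cE_1(\rho+K)&\subset\cE_2(\tau)\,\cP_0(z)\,\cP_1(K),\label{inc1}\\
\cE_0(p-1-\mu+z)\,\cE_2(\tau+K)&\subset\cE_1(\rho+1)\,\cP_0(z)\,\cP_2(K).\label{inc2}
\end{align}
\end{prop}

\begin{proof}
For $x\in\F_q$, $e\geq0$ and $0\leq\alpha\leq w$, Taylor expansion gives
$$
E^{(\alpha)}(f_i^{e+w})(x)=f_i(x)^e\sum_{\alpha_1+\dots+\alpha_v=\alpha}\ \prod_{l=1}^v\binom{e+w}{\alpha_l}(x-b_l^{r_i})^{w-\alpha_l}.
$$
So, as a function of $\bb$,
\begin{equation}\label{taylor}
E^{(\alpha)}(f_i^{e+w})(x)\in f_i(x)^e\,\cP_i(w).
\end{equation}

To prove \eqref{inc1}, consider
$$
F_{\bb}(X,Y)=f_0(X)^{\mu+1+z}f_1(Y)^{\rho+K}.
$$
Let $a\in A$. For every $\bb\in\Omega$ the element $u=f_0(a)$ lies in $H$, so \eqref{rel1} gives
$$
f_0(a)^{\mu+1}f_1(a^{r_1})^{\rho}=f_2(a^{r_2})^{\tau}.
$$
The right side belongs to $\cE_2(\tau)$. By \eqref{taylor}, for all $\alpha<z$ and $\beta<K$, the function $\bb\mapsto E^{(\alpha,\beta)}F_{\bb}(a,a^{r_1})$ lies in $\cE_2(\tau)\cP_0(z)\cP_1(K)$.

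Now let $c:\Omega\to\F_q$ be orthogonal to this space under the pairing $\sum_{\bb}c(\bb)h(\bb)$, and put
$$
g(X,Y)=\sum_{\bb\in\Omega}c(\bb)F_{\bb}(X,Y).
$$
Then $E^{(\alpha,\beta)}g(a,a^p)=0$ for all $a\in A$, $\alpha<z$ and $\beta<K$. Since $\mu+1+z\leq p$ and $\rho+K\leq2Q$, we have $\deg_Xg\leq vp$ and $\deg_Yg\leq2vQ$. As $|A|z>17v^2pQ$, Lemma \ref{zero} forces $g=0$. In other words, $c$ is orthogonal to every coefficient of $F_{\bb}$. These coefficients span the left side of \eqref{inc1}, so \eqref{inc1} follows by duality.

To prove \eqref{inc2}, take instead
$$
F_{\bb}(X,Y)=f_0(X)^{p-1-\mu+z}f_2(Y)^{\tau+K}.
$$
For $a\in A$, relation \eqref{rel2} gives
$$
f_0(a)^{p-1-\mu}f_2(a^{r_2})^{\tau}=f_1(a^{r_1})^{\rho+1}\in\cE_1(\rho+1).
$$
By \eqref{taylor}, the function $\bb\mapsto E^{(\alpha,\beta)}F_{\bb}(a,a^{r_2})$ lies in the right side of \eqref{inc2} for all $\alpha<z$ and $\beta<K$. The points $(a,a^{r_2})$ lie on the curve $X=Y^Q$. Also $p-1-\mu+z\leq p$ and $\tau+K\leq2Q$. Hence Lemma \ref{zero} applies again, and the same duality argument gives \eqref{inc2}.
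\end{proof}

The first inclusion passes from $\cE_1$ to $\cE_2$, and the second passes back. We now compose them. From here on we write $\cU=\cE_1(\rho)$.

\begin{prop}\label{upper}
Under the assumptions \eqref{hyp}, we have
$$
\dim\big(\cU\,\cP_0(p-1)\big)\leq(2^{10}v^8z)^v\dim\cU .
$$
\end{prop}

\begin{proof}
Both $z+1$ and $K$ are less than $p/20$. By Lemma \ref{digits}, none of the four intervals
$$
[\mu+1,\mu+1+z],\quad[\rho+1,\rho+K],\quad[p-\mu,p-1-\mu+z],\quad[\tau+1,\tau+K]
$$
contains a multiple of $p$. We may therefore apply Lemma \ref{lower} to each factor on the left sides of \eqref{inc1} and \eqref{inc2}. Using also $\cE_1(\rho+1)\subset\cU\cP_1(1)$, we obtain
\begin{align}
\Delta_0^{z+1}\Delta_1^K\,\cE_0(\mu)\,\cU&\subset\cE_2(\tau)\,\cP_0\big(z+2v(z+1)\big)\,\cP_1\big((2v+1)K\big),\label{go}\\
\Delta_0^{z}\Delta_2^K\,\cE_0(p-1-\mu)\,\cE_2(\tau)&\subset\cU\,\cP_0\big((2v+1)z\big)\,\cP_1(1)\,\cP_2\big((2v+1)K\big).\label{back}
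\end{align}
Put $\delta=\Delta_0^{2z+1}\Delta_1^K\Delta_2^K$. Multiply \eqref{go} by $\Delta_0^z\Delta_2^K\cE_0(p-1-\mu)$, and then use \eqref{back}. Since $\cE_0(p-1)\subset\cE_0(\mu)\cE_0(p-1-\mu)$, we get
$$
\delta\,\cE_0(p-1)\,\cU\subset\cU\,\cP_0\big((4v+2)z+2v\big)\,\cP_1(8v^2+4v+1)\,\cP_2(8v^2+4v).
$$
Because $v\geq2$ and $z\geq8v$, we have $(4v+2)z+2v+1\leq6vz$ and $8v^2+4v+1\leq11v^2$. Put
$$
\cC=\cP_0(6vz)\,\cP_1(11v^2)\,\cP_2(11v^2).
$$
Lemma \ref{powers} now gives
$$
\delta\, b_l^k\,\cU\subset\cU\,\cC\qquad(1\leq l\leq v,\ 0\leq k\leq p-1).
$$
Applying this once for each $l$, we find that $\delta^v b_1^{k_1}\cdots b_v^{k_v}\,\cU\subset\cU\,\cC^v$ whenever $0\leq k_1,\dots,k_v\leq p-1$. Hence
$$
\delta^v\,\cU\,\cP_0(p-1)\subset\cU\,\cP_0(6v^2z)\,\cP_1(11v^3)\,\cP_2(11v^3).
$$
Multiplication by $\delta$ preserves dimensions, because $\delta$ vanishes nowhere. Finally,
$$
(6v^2z+1)(11v^3+1)^2\leq7\cdot12^2\,v^8z\leq2^{10}v^8z.\qedhere
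$$
\end{proof}

The opposite estimate does not involve the set $A$.

\begin{lem}\label{lowerbound}
If $|B_l|\geq vQ$ for every $l$, then
$$
\dim\big(\cU\,\cP_0(p-1)\big)\geq\frac{p^{v-1}}{v}\dim\cU .
$$
\end{lem}

\begin{proof}
The space $\cU$ is spanned by the functions $G_j(b_1^p,\dots,b_v^p)$, where
$$
G_j(T_1,\dots,T_v)=\sum_{j_1+\dots+j_v=j}\ \prod_{l=1}^v\binom{\rho}{j_l}T_l^{j_l}.
$$
Let $J$ be the set of $j$ for which $G_j$ is a nonzero polynomial modulo $p$. Then $\dim\cU\leq|J|$. Let $J_0$ consist of those $j\in J$ with $j\leq v(p^{s-1}-1)$.

Each $j\in J$ is a sum $j_1+\dots+j_v$ with $\binom{\rho}{j_l}\not\equiv0\pmod p$, and so with $j_l<p^s$. Let $j_l'$ be the least residue of $j_l$ modulo $p^{s-1}$. By Lucas's theorem, $\binom{\rho}{j_l'}\not\equiv0\pmod p$. Hence $j'=j_1'+\dots+j_v'$ lies in $J_0$. Moreover, $(j-j')/p^{s-1}$ is an integer between $0$ and $v(p-1)$. It follows that $|J|\leq vp|J_0|$.

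Now consider the polynomials
$$
T_1^{k_1}\cdots T_v^{k_v}\,G_j(T_1^p,\dots,T_v^p)\qquad(j\in J_0,\ 0\leq k_1,\dots,k_v\leq p-1).
$$
They are nonzero, and no two of them share a monomial. Each has degree less than $vQ\leq|B_l|$ in the variable $T_l$. So they define linearly independent functions on $\Omega$, all lying in $\cU\cP_0(p-1)$. Their number is $p^v|J_0|\geq p^{v-1}|J|/v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Choose pairwise disjoint subsets $B_1,\dots,B_v$ of $B$, each of size $vQ$. If $|A|z>17v^2pQ$, then \eqref{hyp} holds. Since $\cU\neq0$, Proposition \ref{upper} and Lemma \ref{lowerbound} give
$$
p^{v-1}\leq v\,(2^{10}v^8z)^v,
$$
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $N=\lfloor\min(|A|,|B|)/2\rfloor$. Choose disjoint sets $A'\subset A$ and $B'\subset B$, both of size $N$. Then $A'-B'\subset H$. Lemma \ref{trivial} gives $N\leq p^s\sqrt p$, which is enough when $p$ is bounded. So we may assume that $p$ exceeds a large absolute constant. Take
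$$
v=\lceil\log p\rceil,\qquad z=\bigg\lfloor\frac{p}{2^{13}v^8}\bigg\rfloor .
$$
Then $8v\leq z\leq p/40$ and $z\geq p/(2^{14}v^8)$. Also $8^v>2^ve^v>vp$, so
$$
v\,(2^{10}v^8z)^v\leq v\,(p/8)^v<p^{v-1}.
$$
By Theorem \ref{key}, either $N<v^2p^s$ or $N\leq17\cdot2^{14}v^{10}p^s$. This proves the first assertion. For the second, let $H$ be the group of squares and let $A=B$ be a maximum clique.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cubic}]
The group of $d$-th powers in $\F_{p^3}^*$ has order divisible by $p-1$. It therefore contains $\F_p^*$, and $\F_p$ is a clique. The upper bound is the case $s=1$ of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Choose $p_0$ so that $C(\log p)^{10}\leq\sqrt{p/2}$ for all $p\geq p_0$. For these primes, Theorem \ref{main} gives $\omega(P_q)\leq\sqrt{q/2}$. For $p<p_0$ we have $\omega(P_q)\leq\sqrt q\leq p_0^{3/2}p^{s-1}$.
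\end{proof}

\section{A variant of Theorem \ref{main}}\label{sec4}

Proposition \ref{upper} requires only $A$ to be large. It therefore also gives information when $B$ is much smaller than $A$.

\begin{thm}\label{unbalanced}
For every $s\geq1$ there is a constant $C_s$ with the following property. Let $q=p^{2s+1}$ and $L=C_s(\log p)^{11}$, and let $H$ be a proper subgroup of $\F_q^*$. If $A,B\subset\F_q$ satisfy $A-B\subset H\cup\{0\}$ and $|A|\geq Lp^s$, then
$$
|B|\leq L\max\bigg(1,\frac{p^{s+1}}{|A|}\bigg).
$$
\end{thm}

\begin{proof}
Increasing $C_s$ only weakens the statement, and makes it vacuous for any given finite set of primes. So we may assume that $C_s$ and $p$ are large in terms of $s$. Put
$$
v=\lceil\log p\rceil,\qquad k=\min\big(\lfloor|B|/v\rfloor,\,p\big),\qquad z=8v+\bigg\lceil\frac{34v^2p^{s+1}}{|A|}\bigg\rceil .
$$
If $k=0$ there is nothing to prove. Otherwise choose pairwise disjoint subsets $B_1,\dots,B_v$ of $B$, each of size $k$. Let $A'$ be obtained from $A$ by removing their elements. Then $|A'|\geq|A|-vp\geq|A|/2$, so $|A'|z>17v^2p^{s+1}$. Since $z\leq8v+1+34v^2p/L$, we also have
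\begin{equation}\label{small}
2^{11}e^sv^8z<p.
\end{equation}
In particular $z\leq p/40$, and \eqref{hyp} holds for $A'$.

The space $\cU$ contains the constants and has dimension at most $vp^s$. As $k\leq p$, the space $\cP_0(p-1)$ consists of all functions on $\Omega$. Proposition \ref{upper} therefore gives
$$
k^v\leq vp^s\,(2^{10}v^8z)^v,
$$
and so $k\leq2^{11}e^sv^8z$. By \eqref{small} we have $k<p$, which means that $k=\lfloor|B|/v\rfloor$. Hence
$$
|B|<v(k+1)\leq2^{12}e^sv^9z\ll_s(\log p)^{11}\max\bigg(1,\frac{p^{s+1}}{|A|}\bigg).\qedhere
$$
\end{proof}

For fixed $s$ and $\varepsilon>0$, Theorem \ref{unbalanced} gives
$$
|A||B|\leq p^{s+1+o(1)}\qquad\text{whenever}\quad p^{s+\varepsilon}\leq|A|\leq p^{s+1}.
$$
In this range Lemma \ref{trivial} gives only $|A||B|\ll p^{2s+1}$.

\begin{rem}\rm
The argument needs $2s+1$ digits with $s\geq1$. Lemma \ref{lower} requires $z<p$, and the zero estimate then requires $|A|$ to exceed the size $p^s$ of each block. If $q$ is a square, one of the two blocks has size at least $\sqrt q$, so the two inclusions cannot both be obtained below the square root bound. This is as it must be, in view of the subfield cliques. If $q=p$, there are no blocks. Counting dimensions as in the proof of Theorem \ref{unbalanced} then gives only $|A||B|\leq p^{1+o(1)}$, which is weaker than Lemma \ref{trivial}.
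\end{rem}

\end{document}
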